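# An interior point trust region method for random systems of real polynomial equations and inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smale's 17th problem asks for a polynomial-time algorithm that finds a zero of a random complex polynomial system. Smale also raised the question for real systems with inequalities, which we study here. We give a randomized interior point trust region method on the sphere for $n$ Kostlan equations in $n+1$ variables together with $n/(\log n)^{O(1)}$ Kostlan inequalities, all of degree between $2$ and $\log n$. The method runs in polynomial time and returns a certified approximate solution with probability tending to one. For sign constraints, the number of inequalities is optimal up to a polylogarithmic factor, because beyond it no solution exists. The analysis rests on a Wiener chaos estimate in which the inequalities enter only through the Fisher information of the log barrier.

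**Key words.** Smale's 17th problem, semialgebraic feasibility, interior point method, trust region method, Wiener chaos.

**AMS subject classifications.** 65H10, 68Q25, 90C51, 60G15

## 1. Introduction

This paper concerns the feasibility problem

$$\text{find } x\in\mathbb S^n \text{ such that } F_i(x)=0\ \ (1\le i\le n),\qquad F_i(x)\in I_i\ \ (n<i\le n+m). \tag{1.1}$$

Here the $F_i$ are independent Kostlan polynomials of degrees $p_i$ on $\mathbb R^{n+1}$, and $I_i\subseteq[-1,1]$ is an open interval of half-length $\ell_i$. The choice $I_i=(0,1)$ enforces the sign constraint $F_i(x)>0$. The input size $N$ is the total number of coefficients.

Smale [18] posed the complex version without inequalities as his 17th problem. He added that harder questions arise for real systems, and for systems with inequalities. The complex problem was solved by Beltrán and Pardo [3], Bürgisser and Cucker [5], and Lairez [10].

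Over the reals, Subag [20] showed that the equations have zeros with high probability. Montanari and Subag [12] gave a polynomial-time algorithm for $n-O(\sqrt{n\log n})$ equations, and for $n$ equations when the largest degree is at least $(n+1)^2$. Their later work [13] determines the accuracy that Lipschitz algorithms can reach for random equations. None of these results treats inequalities. General algorithms for semialgebraic sets take time exponential in $n$ [2].

Inequalities are a separate difficulty. The zeros of the equations are isolated, and each of them satisfies $m$ sign constraints with probability $2^{-m}$. Generating zeros and testing them therefore takes about $2^m$ trials, even with a perfect sampler. The inequalities have to guide the search from the start.

Interior point methods do this. Extending a Euclidean method of Conn et al. [6], Obara, Okuno, and Takeda [14] developed a Riemannian interior point trust region method. It keeps its iterates strictly feasible, takes trial steps from a trust region in the tangent space through a retraction, and judges them by a log barrier merit function. Their theory gives stationary points of general problems. We use their log barrier, with steps that resemble theirs, to reach solutions of (1.1).

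### 1.1. Our contribution

We count operations on real numbers. Elementary functions, Gaussian sampling, and dense eigenvalue computations are primitives. The last of these also solves trust region subproblems [1]. Certified approximate solutions are defined in Section 2.2.

**Theorem 1.1.** *Suppose that $2\le p_i\le\log n$ for all $i$, and that*

$$\sum_{i>n}\ell_i^{-2}\le \frac{n}{(\log n)^{25}}. \tag{1.2}$$

*The method of Section 3 performs $N^{O(1)}$ operations and returns a certified approximate solution of (1.1) with probability $1-o(1)$ as $n\to\infty$. The estimate is uniform in the degrees and the intervals.*

**Corollary 1.2.** *Consider at most $n$ equations and $m$ constraints $F_i(x)>0$, with degrees as above.*

1. *If $m\le n/(4\log^{25}n)$, a solution is found in polynomial time with probability $1-o(1)$.*
2. *If there are $n$ equations and $m-\frac12\sum_{i\le n}\log_2p_i\to\infty$, then with probability $1-o(1)$ no solution exists.*

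*Proof.* For item 1, add random quadratic equations until there are $n$, and take $I_i=(0,1)$. For item 2, the equations have $2\prod_{i\le n}\sqrt{p_i}$ zeros in expectation [17]. Multiply by $2^{-m}$ and apply Markov's inequality. ∎

**Table 1.** Polynomial-time algorithms for Kostlan systems in $n+1$ variables.

| Reference | Field | Equations | Inequalities | Guarantee |
|---|---|---|---|---|
| [3, 10] | $\mathbb C$ | $n$ | none | on average |
| [12] | $\mathbb R$ | $n-O(\sqrt{n\log n})$ | none | high probability |
| [12], $\max p_i\ge(n+1)^2$ | $\mathbb R$ | $n$ | none | high probability |
| Theorem 1.1 | $\mathbb R$ | $n$ | $n/(\log n)^{O(1)}$ | high probability |

The result has three limits. It holds with high probability, and it is not a bound on the average running time. A polylogarithmic gap separates the two parts of Corollary 1.2. The exponents are very large, so we report no experiments.

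Several ingredients besides [14] come from earlier work:

- The random start system with a known solution follows [3].
- Orthogonal steps that expose fresh Gaussian coefficients follow Subag [19].
- Annealing was analyzed through weak functional inequalities in [8].
- Estimates graded by chaos degree come from the theory of tagged particles [16].
- The scaling $\ell_i^{-2}$ in (1.2) is familiar from the symmetric binary perceptron [7].

The main new step is Proposition 4.3.

### 1.2. Paper organization

Section 2 collects standard facts, and Section 3 describes the method. Sections 4 and 5 analyze its global and local phases. Section 6 lists open questions. The appendix proves two lemmas on Gaussian matrices.

## 2. Preliminaries

### 2.1. Notation

Put $\Lambda=\log n$ and $\lambda=\log\Lambda$, and let $n$ be large. The letters $c,C$ denote positive absolute constants. Note that $m\le n$ and $N\le e^{2\Lambda^2}$. We write $|\cdot|$ for the Euclidean norm, $J^+$ for the pseudoinverse, and $R_x(s)=(x+s)/|x+s|$ for the retraction at $x$.

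A Kostlan polynomial is $\sum_{|\alpha|=p}\sqrt{p!/\alpha!}\,\xi_\alpha x^\alpha$, where the $\xi_\alpha$ are independent standard Gaussians. Their law is denoted by $\gamma$. Rotations of $x$ act orthogonally on $\xi$.

At the point $e_0$, the *level* of $\xi_\alpha$ is $p-\alpha_0$. Level 0 is the value, and level 1 is the tangential gradient divided by $\sqrt p$. Level $p$ is called *top*.

### 2.2. Approximate solutions

We use the Newton–Kantorovich theorem [15], which holds in arbitrary norms.

**(K)** Suppose $\|Df(w)^{-1}\|\le b$ and $2b\|f(w)\|\le\delta$. Suppose also that $Df$ is $L$-Lipschitz on the ball of radius $\delta$ about $w$, with $bL\delta\le1/4$. Then the Newton iterates $w_l$ stay in this ball and converge to a zero $w^*$, with $\|w_l-w^*\|\le2^{1-2^l}\delta$. On the ball, $\|Df^{-1}\|\le2b$.

For $x\in\mathbb S^n$ and $w\perp x$, define the pullback $f_i(w)=F_i(x+w)/\sqrt{p_i}$ for $i\le n$. Put
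$$L=4\Lambda^2|\xi|,\qquad b=\|Df(w)^{-1}\|_F,\qquad \delta=2b|f(w)|.$$
The pair $(x,w)$ is a *certified approximate solution* if

- $|w|+\delta\le1/\Lambda$ and $bL\delta\le1/4$, and
- for every $i>n$, the value $F_i(R_x(w))$ lies in $I_i$ at distance more than $L\delta$ from the endpoints.

On $|w|\le1/\Lambda$, the number $L$ bounds the Lipschitz constants of $Df$ and of $F_i\circ R_x$. By (K), Newton's method then converges quadratically to a solution of (1.1), and every iterate satisfies the inequalities.

### 2.3. Gaussian estimates

**(G1)** (Szarek [21].) The $l$-th smallest singular value of an $n\times n$ standard Gaussian matrix lies in $[cl/\sqrt n,\,Cl/\sqrt n]$, except with probability $Ce^{-cl}$.

**(G2)** Consider a centered Gaussian tensor whose covariance is at most the identity. On subspaces of dimensions at most $d_1,\dots,d_l$, its injective norm is at most $2\sum_i\sqrt{d_i}$, except with probability $e^{-\max_i d_i/2}$. This follows from the Sudakov–Fernique inequality and Gaussian concentration [11].

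**(G3)** The entry $((JJ^\top)^{-1})_{ii}$ is the inverse squared distance of row $i$ from the span of the other rows. If $Z\sim N(z,\delta^2I_d)$ and $d\ge4$, then $\mathbb E|Z|^{-2}\le\min\{1/((d-2)\delta^2),\,|z|^{-2}\}$, because $|\cdot|^{-2}$ is superharmonic.

**(G4)** Under a product density $\prod_ie^{-V_i}$, integration by parts gives
$$\mathbb E\Big|\sum_i(V_i'-\partial_i)X_i\Big|^2=\sum_i\mathbb E\,V_i''|X_i|^2+\sum_{i,l}\mathbb E\langle\partial_lX_i,\partial_iX_l\rangle .$$
The last sum is at most $\sum_{i,l}\mathbb E|\partial_lX_i|^2$ in absolute value. For a standard Gaussian coordinate $\xi$, we write $\partial^*=\xi-\partial$.

## 3. Proposed method

### 3.1. Overview

We first give the feasible set an interior. Put $q=\lceil\Lambda^7\rceil$ and $\omega=\Lambda^7/\sqrt n$, and impose $|F_i(x)-\bar y_i|<\kappa_i$, where

$$(\bar y_i,\kappa_i)=\begin{cases}(0,\ n^{-2}) & i\le n-q,\\ (0,\ \omega) & n-q<i\le n,\\ (\text{center of } I_i,\ \ell_i/2) & i>n.\end{cases}$$

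The first $n-q$ constraints are *tight*, and the others are *loose*. By (1.2),

$$\mathcal I:=\sum_{i\text{ loose}}\kappa_i^{-2}\le 2n/\Lambda^7 .$$

The barriers and the merit function are

$$V_i(y)=-16\log\Big(1-\frac{(y-\bar y_i)^2}{\kappa_i^2}\Big),\qquad U(F,x)=\sum_i\Big(V_i(F_i(x))-\tfrac12F_i(x)^2\Big).$$

We set $U=\infty$ outside the strictly feasible set. Let $\rho\propto e^{-U}$ be normalized so that $\mathsf P=\rho\,d\gamma\,dx$ is a probability measure.

Under $\mathsf P$, the point $x$ is uniform, and the values $F_i(x)$ are independent with densities proportional to $e^{-V_i}$. All other coefficients at $x$ are independent standard Gaussians. Thus $\mathsf P$ is easy to sample. Up to a constant factor, $\mathcal I$ is the total Fisher information of the loose values.

The global phase finds a point $x$ for which $(F,x)$ has law close to $\mathsf P$. The local phase then solves the equations within distance $\Lambda^{O(1)}/\sqrt n$ of $x$.

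### 3.2. Outer and inner iterations

Put $\tau=N^{-100}$, $h=\tau^2$, and $S=\tau^{-5}$.

**Algorithm 1.** Draw $(F^0,x)$ from $\mathsf P$. For $j=1,\dots,S$, put $t=j\pi/(2S)$ and $F^t=\cos t\,F^0+\sin t\,F$, and repeat the following inner iteration $S$ times.

1. With probability $1/2$, or if $U(F^t,x)=\infty$, do nothing.
2. Otherwise, draw $s$ uniformly from the trust region $\{s\perp x:|s|\le h\}$ and put $x'=R_x(s)$.
3. Replace $x$ by $x'$ with probability $\min\{1,\,e^{U(F^t,x)-U(F^t,x')}\}$.

Infeasible trial points are always rejected, as in [14]. Unlike in [14], the trial steps are random, and the outer iteration moves the data while the barrier parameter stays fixed.

### 3.3. Local phase

At the output $x$, expand the pullback as

$$f(w)=a+\Gamma w+\mathcal Q(w,w)+\mathcal R(w),\qquad w\in x^\perp\cong\mathbb R^n.$$

Here $\mathcal Q$ is symmetric bilinear, and $\mathcal R$ collects the terms of degree at least three. Put
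$$k=\lceil\lambda^7\rceil,\qquad \varsigma_i^2=\frac{2}{p_i-1},\qquad \bar n=\sum_{i\le n}\varsigma_i^{-2}\in[n/2,\,n\Lambda].$$
The last $k$ equations are *deferred*. The others are *kept*, and their model is

$$\Phi_i(w)=\varsigma_i\big(a+\Gamma w+\mathcal Q(w,w)\big)_i,\qquad i\le n-k.$$

The trust region radii are fixed in advance. Let $C_0\ge1$ be the constant of Lemma 5.1. Put $\epsilon=10^{-5}$, $\vartheta=(1-\epsilon/(8C_0^2))^{2/3}$, and $K_j=\vartheta^{j-1}\Lambda^{23}$. Let $j_1=O(\lambda)$ be the last index with $K_j\ge\lambda^2$, and put $j_2=j_1+\lceil10\log_2\lambda\rceil$. Define

$$\Delta_j^2=\epsilon K_j/\bar n\quad(j\le j_1),\qquad B_{j_1}=\lambda^{-2}\Delta_{j_1}^{-2},$$
$$\Delta_{j+1}^2=2\Delta_j^4B_j,\qquad B_{j+1}=\lambda B_j\quad(j_1\le j<j_2).$$

A *run* constructs $w_j=d_1+\dots+d_j$ with $|d_j|=\Delta_j$. Write $H_j=\{d_1,\dots,d_j\}^\perp$ and $J_j=D\Phi(w_j)|_{H_j}$.

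1. Put $v=-J_0^+\Phi(0)$, and abort if $|v|>\Delta_1/2$. Let $W_0$ be spanned by the right singular vectors of $J_0$ for its $\lceil K_1\rceil$ smallest singular values, counting the kernel. Put $d_1=v+z$, where $z$ is uniform on the sphere in $W_0\cap v^\perp$ for which $|d_1|=\Delta_1$.
2. For $1\le j<j_2$, let $v$ be the least-norm solution of the subproblem
$$\min_{v\in H_j}|\Phi(w_j)+J_jv|\quad\text{subject to}\quad|v|\le\Delta_{j+1}.$$
Add a vector of $\ker J_j$ to obtain a step $d_{j+1}$ of length $\Delta_{j+1}$.

**Algorithm 2.** Perform $T=\lceil e^{\lambda^{46}}\rceil=n^{o(1)}$ independent runs. From each endpoint $w_{j_2}$, perform $n$ Newton iterations on $f$. Return a result that passes the test of Section 2.2, if there is one.

Both algorithms take $N^{O(1)}$ operations.

## 4. Global convergence analysis

### 4.1. Slowly varying functions

Extend $\mathsf P$ by an independent Kostlan system $\dot F$, and let $\xi$ be the coefficient vector of $(F,\dot F)$. In this subsection, $\|\cdot\|$ is the norm of $L^2(\mathsf P)$.

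Let $\psi(\xi,x)$ be smooth and invariant under simultaneous rotation of the polynomials and the point. Assume that

$$|\psi|\le1,\qquad|\nabla_\xi\psi|\le\tau^{-1/2}. \tag{4.1}$$

Put $\phi(\xi)=\psi(\xi,e_0)$ and $\mathcal E=\|\nabla_x\psi\|^2$. We will show that if $\mathcal E$ is small, then $\psi$ is almost uncorrelated with the change of $\rho$ in an outer iteration.

Write $y_i=F_i(e_0)$ and $\dot y_i=\dot F_i(e_0)$. Let $J$ be the $(n-q)\times n$ matrix of level-one coefficients of the tight $F_i$. Let $\Pi$ be the orthogonal projector onto $\ker J$, which has dimension $q$.

We assign a *weight* to each coefficient:

- For a tight $F_i$, the value has weight 0, and level $l\ge1$ has weight $l-1$.
- For a loose $F_i$ and for every $\dot F_i$, level $l$ has weight $l$.

The *base variables* $y,\dot y,J$ are those of weight 0. The remaining coefficients are standard Gaussians, independent of the base variables.

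Expand $\phi$ in Hermite polynomials of the remaining coefficients. This gives $\phi=\sum_{j\ge0}\phi_j$, where $\phi_j$ collects the terms of total weight $j$. A coefficient of positive weight has level at most twice its weight. Hence, for fixed base variables, every $\chi$ of weight at most $j$ satisfies

$$\sum_{\beta\text{ of positive weight}}\operatorname{level}(\beta)\,\|\partial_\beta\chi\|^2\le2j\|\chi\|^2. \tag{4.2}$$

Let $\mathcal A$ be the set of coefficients that are neither top nor tight values. Put $\mathcal N_j=\sum_{\alpha\in\mathcal A}\|\partial_\alpha\phi_j\|^2$. By (4.1), $\mathcal N_j\le1/\tau$.

For $1\le b\le n$, put $\alpha^b=\alpha-e_0+e_b$ and $w_{\alpha b}=\sqrt{\alpha_0(\alpha_b+1)}$. By invariance, moving $x$ along $e_b$ has the same effect as applying $x_0\partial_{x_b}-x_b\partial_{x_0}$ to every polynomial. The $b$-th component of $\nabla_x\psi$ is therefore
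$$\sum_\alpha w_{\alpha b}(\xi_{\alpha^b}\partial_\alpha-\xi_\alpha\partial_{\alpha^b})\phi,$$
where the sum runs over the non-top coefficients of all the polynomials. For $\alpha\in\mathcal A$ we substitute $\xi_{\alpha^b}=\partial^*_{\alpha^b}+\partial_{\alpha^b}$ and obtain

$$\nabla_x\psi=J^\top\big(\sqrt{p_i}\,\partial_{y_i}\phi\big)_{i\text{ tight}}+A^+\phi-A^0\phi-A^-\phi, \tag{4.3}$$

where

$$A^+_b=\sum_{\alpha\in\mathcal A}w_{\alpha b}\partial^*_{\alpha^b}\partial_\alpha,\qquad A^0_b=\sum_{i\text{ tight}}\sqrt{p_i}\,y_i\partial_{J_{ib}},\qquad A^-_b=\sum_{\alpha\in\mathcal A}w_{\alpha b}(\xi_\alpha-\partial_\alpha)\partial_{\alpha^b}.$$

These operators change the weight by $+1$, $0$, and $-1$, respectively. The projector $\Pi$ depends only on $J$ and annihilates the first term of (4.3). Consequently,

$$\|\Pi(A^+\phi_j-A^0\phi_{j+1}-A^-\phi_{j+2})\|^2\le\mathcal E. \tag{4.4}$$

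Since the tight values are at most $n^{-2}$, we also have $\|A^0\phi_j\|^2\le\Lambda n^{-3}\mathcal N_j$.

The next lemma says that a slowly varying function of $J$ cannot stay aligned with $\ker J$.

**Lemma 4.1.** *Let $Y$ be a function of $J$ with values in $\mathbb R^n\otimes\mathcal H$, where $\mathcal H$ is a Hilbert space. Then*

$$\mathbb E|\Pi Y|^2\le\frac{Cq\Lambda^2}{n}\,\mathbb E\big(|Y|^2+|\nabla_JY|^2\big)+Ce^{-cq}\big(\mathbb E|Y|^4\big)^{1/2}.$$

*Proof.* See Appendix A. ∎

**Lemma 4.2.** *For $j\le\Lambda^3$,*

$$\|\Pi A^+\phi_j\|^2\ge\frac q2\,\mathcal N_j,\qquad\|\Pi A^-\phi_j\|^2\le\frac{Cq}{\Lambda}\,\mathcal N_j+\frac{Cjq\Lambda^3}{n}.$$

*Proof.* **Lower bound.** Fix the base variables, and rotate $\mathbb R^n$ so that $e_1,\dots,e_q$ span $\ker J$. Apply (G4) to $A_b^+\phi_j$, using $1\le w_{\alpha b}^2\le\Lambda^2$. This gives
$$\|A_b^+\phi_j\|^2\ge\sum_{\alpha\in\mathcal A}\Big(\|\partial_\alpha\phi_j\|^2-\Lambda^2\sum_{\beta}\|\partial_\beta\partial_\alpha\phi_j\|^2\Big),$$
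where $\beta$ runs over the coefficients of positive weight with $\beta_b\ge1$. Sum over $b\le q$, use (4.2), and average over the base variables. The result is at least $(q-2j\Lambda^2)\mathcal N_j\ge q\mathcal N_j/2$.

**Upper bound.** Since $A^-\phi_0=0$, assume $j\ge1$. Split $A^-=A^-_G+A^-_L$, where $A_L^-$ contains the terms in which $\alpha$ is a loose value.

In $A_G^-$ we have $\xi_\alpha-\partial_\alpha=\partial_\alpha^*$. For $\chi$ of weight $j$, (G4) and (4.2) give

$$\|A_G^-\chi\|^2\le2\Lambda j\Big(\|\chi\|^2+\sum_{\alpha\in\mathcal A}\|\partial_\alpha\chi\|^2\Big).$$

Let $\bar\phi_j$ be the conditional expectation of $\phi_j$ given the top coefficients and the tight values. Since $V_i''\ge1$, the Poincaré inequality gives $\|\phi_j-\bar\phi_j\|^2\le\mathcal N_j$. Hence

$$\|A_G^-(\phi_j-\bar\phi_j)\|^2\le4\Lambda j\,\mathcal N_j. \tag{4.5}$$

The function $A_G^-\bar\phi_j$ is affine in $J$ and has squared norm at most $2\Lambda j$. Its gradient norm and its $L^4$ norm are therefore controlled by its $L^2$ norm. Lemma 4.1 yields $\|\Pi A_G^-\bar\phi_j\|^2\le Cjq\Lambda^3/n$.

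It remains to treat $A_L^-$, which is where the barrier is used. Direct differentiation gives $V_i''\le32\kappa_i^{-2}+V_i'^2/10$. Combine this with the identity $\mathbb E[V_i'^2\chi^2]=\mathbb E[V_i''\chi^2]+2\mathbb E[V_i'\chi\,\partial_{y_i}\chi]$ to get

$$\mathbb E[(V_i'^2+V_i'')\chi^2]\le C\big(\|\partial_{y_i}\chi\|^2+\kappa_i^{-2}\|\chi\|^2\big). \tag{4.6}$$

For loose $i$, let $Y_i\in\mathbb R^n$ be the gradient of $\phi_j$ with respect to the level-one coefficients of $F_i$. Put $X_i=\sqrt{p_i}\,\Pi Y_i$. Then
$$\Pi A_L^-\phi_j=\sum_{i\text{ loose}}(V_i'-\partial_{y_i})X_i+\sum_{i\text{ loose}}(y_i-V_i')X_i.$$
Apply (G4) to the first sum and Cauchy–Schwarz to the second. Since $|y_i|\le1$, inequality (4.6) gives
$$\|\Pi A_L^-\phi_j\|^2\le C\big(\|\nabla_yX\|^2+\mathcal I\|X\|^2\big),$$
where $\nabla_y$ is taken in the loose values.

These level-one coefficients have weight one, and they are not top because $p_i\ge2$. Hence
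$$\|Y\|^2\le\mathcal N_j,\qquad \|\nabla_JY\|^2+\|\nabla_yY\|^2\le j\mathcal N_j.$$
Also $\mathbb E[|Y|^2\mid J]\le j$, because $|\phi|\le1$. Lemma 4.1 now gives
$$\|\Pi A_L^-\phi_j\|^2\le C\Lambda j\Big(1+\frac{\mathcal Iq\Lambda^2}{n}\Big)\mathcal N_j+Cj\Lambda\mathcal Ie^{-cq}.$$
Inserting $j\le\Lambda^3$ and $\mathcal I\le2n/\Lambda^7$ proves the upper bound. ∎

**Proposition 4.3.** *Under (4.1),*

$$\Big|\mathbb E\sum_i(\dot y_i\partial_{y_i}-y_i\partial_{\dot y_i})\phi\Big|\le Cn\sqrt{\mathcal E}+\frac C\Lambda.$$

*Proof.* By (4.4) and Lemma 4.2, for $j\le\Lambda^3-2$,
$$\mathcal N_j\le\frac C\Lambda(\mathcal N_{j+1}+\mathcal N_{j+2})+C\Big(\mathcal E+\frac{(j+2)\Lambda^3}{n}\Big).$$
Multiply by $2^{-j}$ and sum over $j$. The first term on the right is absorbed by the left side, apart from a boundary term of size at most $C2^{-\Lambda^3}/\tau\le1/n$. Thus

$$\mathcal N_0+\mathcal N_1\le C(\mathcal E+\Lambda^3/n). \tag{4.7}$$

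There are at most $\mathcal I$ loose constraints. So the terms $\dot y_i\partial_{y_i}$ with $i$ loose, together with all the terms $y_i\partial_{\dot y_i}$, contribute at most $C\sqrt{\mathcal I\mathcal N_0}$.

For the remaining terms, put $z=(\dot y_i/\sqrt{p_i})_{i\text{ tight}}$ and $u=J^+z$. By (G3), $\|u\|^2\le2n/q$. Since $u$ depends only on base variables, (4.3) gives

$$\mathbb E\sum_{i\text{ tight}}\dot y_i\partial_{y_i}\phi=\mathbb E\langle u,\ \nabla_x\psi+A^0\phi_0+A_G^-\phi_1+A_L^-\phi_1\rangle.$$

The first two terms are at most $\|u\|\big(\sqrt{\mathcal E}+\sqrt{\Lambda n^{-3}\mathcal N_0}\big)$.

For the third term, note that $A_G^-\bar\phi_1$ does not depend on $\dot y$, while $u$ is linear in $\dot y$. By (4.5), this term is at most $C\sqrt{n\Lambda\mathcal N_1/q}$.

For the fourth term, take the $Y_i$ above with $j=1$, and integrate over the loose values. The term becomes $\mathbb E\langle u,\bar Y\rangle$, where $\bar Y$ is the average of $\sum_i\sqrt{p_i}(y_i-V_i')Y_i$ over those values. By Cauchy–Schwarz and (4.6),
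$$\|\bar Y\|^2+\|\nabla_J\bar Y\|^2\le C\Lambda\mathcal I\mathcal N_1.$$
Put $Z_{ib}=\mathbb E_{\dot y}[z_i\bar Y_b]$. By Bessel's inequality, $Z$ satisfies the same bound.

Now $(J^+)_{bi}=\partial\Xi/\partial J_{ib}$ for $\Xi=\frac12\log\det JJ^\top$. The determinant is a product of independent $\chi^2_l$ variables with $q<l\le n$, so $\operatorname{Var}\Xi\le C\Lambda$. Integration by parts and (G4) give
$$|\mathbb E\langle u,\bar Y\rangle|=\Big|\mathbb E\Big[(\Xi-\mathbb E\Xi)\sum_{i,b}\partial^*_{J_{ib}}Z_{ib}\Big]\Big|\le C\Lambda\sqrt{\mathcal I\mathcal N_1}.$$
Inserting (4.7) and the values of $q$ and $\mathcal I$ in these bounds proves the claim. ∎

### 4.2. Convergence of Algorithm 1

**Theorem 4.4.** *The law of $(F,x)$ at the end of Algorithm 1 is within $C/\Lambda$ of $\mathsf P$ in total variation.*

*Proof.* Both laws are rotation invariant. It therefore suffices to test them against an invariant function $\psi_{S+1}(F,x)$ with values in $[0,1]$.

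Integrals below are taken against $\gamma(dF^0)\gamma(dF)dx$. Put $\rho_t=\rho(F^t,x)$ and $t_j=j\pi/(2S)$. Let $\mathcal K_j$ be the kernel of one inner iteration at $t_j$, and put $\psi_j=\mathcal K_j^S\psi_{j+1}$. Since $\mathcal K_j$ preserves $\rho_{t_j}$, the difference of the two expectations is

$$\sum_{j=1}^S\int(\rho_{t_j}-\rho_{t_{j-1}})\psi_j.$$

Because $\kappa_i\ge n^{-2}$, direct differentiation bounds the $L^1$ norms of $\ddot\rho_t$ and $\nabla_\xi\dot\rho_t$ by $Cn^6$. It is therefore enough to prove $|\int\dot\rho_{t_j}\psi_j|\le C/\Lambda$ for each $j$.

Fix $j$. Use as coordinates the coefficients $\xi$ of $(F^t,\dot F^t)$ at $t=t_j$, which are again standard Gaussian. From now on write $F$ for $F^t$. The kernel $\mathcal K_j$ is reversible and positive semidefinite, so the spectral theorem gives

$$\mathcal D:=\int\mathbb E_{x'}\Big[\min\{\rho(F,x),\rho(F,x')\}\big(\psi_j(\xi,x')-\psi_j(\xi,x)\big)^2\Big]\le\frac4S.$$

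Let $\xi'=\sqrt{1-\tau}\,\xi+\sqrt\tau\,\xi''$, where $\xi''$ is an independent Gaussian vector. Put $\psi(\xi,x)=\mathbb E_{\xi''}\psi_j(\xi',x)$. This function is invariant and satisfies (4.1), and its Hessian in $\xi$ is bounded by $C/\tau$. The smoothing operator is self-adjoint, so
$$\Big|\int\dot\rho\,(\psi-\psi_j)\Big|\le C\sqrt\tau\,\|\nabla_\xi\dot\rho\|_{L^1}\le Cn^6\sqrt\tau.$$

We next bound $\mathcal E$. Let $F'$ be the system that corresponds to $\xi'$. Under $\mathsf P$, the following two properties hold for all $i$, except with probability $Cn\tau^{17/3}$:

- $F_i(x)$ is at distance at least $\tau^{1/3}\kappa_i$ from the ends of its interval.
- $F_i'(x)$ and $F_i'(x')$ are within $\tau^{2/5}$ of $F_i(x)$.

On this event, $\rho(F,x)\le e\min\{\rho(F',x),\rho(F',x')\}$. Jensen's inequality then gives
$$\mathbb E_{\mathsf P}\big(\psi(\xi,x')-\psi(\xi,x)\big)^2\le e\mathcal D+Cn\tau^{17/3}\le C\tau^5.$$

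By invariance, a step of length $|s|$ rotates $\xi$ at speed at most $\Lambda|\xi||s|$. Hence
$$\psi(\xi,x')-\psi(\xi,x)=\langle\nabla_x\psi,s\rangle+O\big(h^2\Lambda^2(1+|\xi|^2)/\tau\big).$$
It follows that $h^2\mathcal E/(n+2)\le C\tau^5$, and so $\mathcal E\le Cn\tau$.

Finally, $\dot\rho=\sum_i(\dot y_i\partial_{y_i}-y_i\partial_{\dot y_i})\rho$, and this vector field preserves $\gamma$. Thus $\int\dot\rho\,\psi$ is, up to sign, the quantity bounded in Proposition 4.3. ∎

## 5. Local convergence analysis

By Theorem 4.4, we may assume that $(F,x)$ has law $\mathsf P$. Then $a$, $\Gamma$, $\mathcal Q$, $\mathcal R$, and the inequality polynomials are independent. The matrix $\Gamma$ is standard Gaussian, and each $\varsigma_i\mathcal Q_i$ is a Kostlan quadratic form. Also $|a|^2\le2\Lambda^{21}/n$.

The radii satisfy
$$\epsilon\Lambda^{22}/n\le\Delta_1^2\le\Lambda^{23}/n,$$
and the endpoint $w$ of any completed run satisfies $\Delta_1\le|w|\le C_1\Delta_1$ for an absolute constant $C_1$.

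### 5.1. Convergence of one run

The step $d_j$ is chosen before the restriction of the quadratic forms to $H_{j-1}$ is examined. Given the past, that restriction is again Kostlan. Therefore

$$\Phi(w_j)=r_j+\Delta_j^2g_j,\qquad J_j=J_{j-1}|_{H_j}+\sqrt2\,\Delta_jG_j, \tag{5.1}$$

where $r_j=\Phi(w_{j-1})+J_{j-1}d_j$. The vector $g_j$ and the matrix $G_j$ are standard Gaussian, independent of each other and of the past.

Extend $G_j$ to $\mathbb R^n$ by independent Gaussian columns, and put $\tilde J_j=J_0+\sqrt2\sum_{l\le j}\Delta_lG_l$. Then $J_j=\tilde J_j|_{H_j}$. The rows of $\tilde J_j$ are independent and isotropic Gaussian, with variances in $[\varsigma_i^2,2\varsigma_i^2]$.

**Lemma 5.1.** *For an absolute constant $C_0$, the following hold for all $1\le j\le j_1$ with probability $1-o(1)$.*

1. *$\tilde J_{j-1}$ has norm at most $C_0K_j/\sqrt{\bar n}$ on some subspace of dimension at least $2K_j$.*
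2. *Put $K'=K_j/640$ and $\zeta=K'^2/\bar n$. Every restriction $J'$ of $\tilde J_j$ to a subspace of codimension at most $j+1$ satisfies $\zeta\operatorname{tr}(J'J'^\top+\zeta)^{-1}\le5K'$.*
3. *$\|\tilde J_{j_1-1}^+\|_F^2\le\lambda\bar n/k$.*

*Proof.* For item 1, complete $\tilde J_{j-1}$ to a square matrix $\Sigma\bar\Gamma$. Here $\bar\Gamma$ is standard Gaussian, and $\Sigma$ is diagonal with $\Sigma_{ii}^2\in[\varsigma_i^2,2\varsigma_i^2]$. Let the columns of $O$ be the left singular vectors of $\bar\Gamma$ for its $l=\lceil2K_j\rceil$ smallest singular values.

This frame is uniformly distributed. The entries of $O^\top\Sigma^{-2}O$ have variance $O(\Lambda^2/n)$, so $O^\top\Sigma^{-2}O\succeq\bar n/(4n)$ except with probability $\Lambda^C/n$. Testing $(\Sigma\bar\Gamma)^\top$ on the range of $\Sigma^{-1}O$ and using (G1) gives $l$ singular values below $Cl/\sqrt{\bar n}$.

For item 2, delete $\lceil K'\rceil$ rows of $\tilde J_j$. By (G3), the squared Frobenius norm of the pseudoinverse of the remaining matrix is a weighted sum of inverse $\chi^2$ variables. The weights sum to at most $\bar n$, and each variable has at least $K'+k$ degrees of freedom. By Minkowski's and Chebyshev's inequalities, the sum is at most $2\bar n/K'$, except with probability $C/K'$. Interlacing then bounds the trace in item 2 by $(j+1)+\lceil K'\rceil+2K'\le5K'$.

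Item 3 follows from (G3) and Markov's inequality. The failure probabilities add up to $o(1)$, because $\sum_{j\le j_1}1/K_j=O(\lambda^{-2})$. ∎

**Lemma 5.2.** *Let $J'$ have $k'\ge4$ more columns than rows. Suppose that, after omitting $e$ of its singular values, the inverse squares of the others sum to at most $B$. If $G$ is standard Gaussian and $\delta^2B\le1/2$, then*

$$\mathbb E\|(J'+\delta G)^+\|_F^2\le2B+\frac{2e}{(k'-1)\delta^2}.$$

*Proof.* See Appendix A. ∎

Call a run *successful* if $r_{j_2}=0$ and $\|J_{j_2}^+\|_F^2\le\Lambda^2n$.

**Proposition 5.3.** *A run is successful with probability $1-o(1)$. Moreover, $\Delta_{j_2}^2\le e^{-\lambda^{10}}/n$.*

*Proof.* **Steps up to $j_1$.** We show by induction that $|r_j|\le\varrho_j:=2C_0^2K_j^{3/2}/\bar n$.

In the first step, (G3) gives $\mathbb E[|v|^2\mid a]\le|a|^2/(k-1)$, so $|v|^2\le\Lambda^{21}/n=o(\Delta_1^2)$ with probability $1-o(1)$. Lemma 5.1 then gives $|r_1|=|J_0z|\le\varrho_1$.

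Suppose that the bound holds for some $j<j_1$. Drop the index $j$ from $r,\varrho,K,\Delta,g,G$, and put $\sigma=C_0K/\sqrt{\bar n}$. By Lemma 5.1, there is a subspace $W\subseteq H_j$ of dimension at least $K$ on which $\|J_{j-1}\|\le\sigma$. It can be chosen as a function of the past.

Let $\hat r$ be a unit vector along $r$, and let $P$ project onto $\hat r^\perp$. Let $h_W$ be the projection of $J_j^\top\hat r$ onto $W$. By (5.1), $|h_W|\ge\Delta\sqrt K$ except with probability $C/K$. Put $z=-h_W/|h_W|$, and choose $\theta\in[0,\Delta/2]$ so that $\theta|h_W|=\min\{|r|,\Delta^2\sqrt K/2\}$. Then

$$\Phi(w_j)+\theta J_jz=\big[(|r|-\theta|h_W|)\hat r+\theta PJ_{j-1}z\big]+e_j,\qquad e_j=\Delta^2g+\sqrt2\,\theta\Delta PGz.$$

The two terms in the bracket are orthogonal, so its norm is at most
$$\sqrt{(\varrho-\Delta^2\sqrt K/2)^2+\Delta^2\sigma^2/4}\le\varrho-\frac{\Delta^2\sqrt K}{2}+\frac{\Delta^2\sigma^2}{4\varrho}=\varrho-\frac38\Delta^2\sqrt K.$$

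Condition on the past and on $G^\top\hat r$. The vector $e_j$ is then centered Gaussian with covariance at most $\frac32\Delta^4$, and it is independent of $J'=J_j|_{H_j\cap z^\perp}$. By item 2 of Lemma 5.1 and Chebyshev's inequality, except with probability $C/K$,
$$\min_{v'}\big\{|e_j+J'v'|^2+\zeta|v'|^2\big\}=\zeta\,e_j^\top(J'J'^\top+\zeta)^{-1}e_j\le10K'\Delta^4=\frac{K\Delta^4}{64}.$$
The minimizer satisfies $|v'|^2\le6400\epsilon\Delta^2\le\Delta^2/4$.

Hence $\theta z+v'$ is feasible for the next subproblem. Its residual is at most $\varrho-\Delta^2\sqrt K/4=\varrho_{j+1}$, which completes the induction.

**Remaining steps.** We show by induction on $j\ge j_1$ that

$$\|J_j^+\|_F^2\le B_j,\qquad|J_j^+\Phi(w_j)|^2\le\Delta_j^4B_j. \tag{5.2}$$

For $j=j_1$, interlacing and item 3 of Lemma 5.1 allow us to apply Lemma 5.2 with $e=j_1$, $B=\lambda\bar n/k$, and $\delta^2=2\Delta_j^2$. It gives $\mathbb E\|J_j^+\|_F^2\le C\lambda^{-4}\Delta_j^{-2}$. By (G3),
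$$\mathbb E|J_j^+r_j|^2\le\frac{C\varrho_j^2}{k\Delta_j^2}\le C\lambda^{-5}\Delta_j^2.$$
Markov's inequality now yields (5.2), except with probability $C\lambda^{-2}$.

Assume (5.2) for some $j$. The subproblem is then solved by the Newton step, so $r_{j+1}=0$. At least half of $|d_{j+1}|^2$ lies in $\ker J_j$. Restricting $J_j$ to $H_{j+1}$ therefore reduces $J_jJ_j^\top$ by at most a factor of 2 in the semidefinite order.

Put $\beta_j=\Delta_j^2B_j$. Then $\beta_{j_1}=\lambda^{-2}$ and $\beta_{j+1}=2\lambda\beta_j^2$. So Lemma 5.2 applies with $e=0$ and $B=2B_j$. By Markov's inequality, (5.2) holds for $j+1$ except with probability $C/\lambda$.

There are only $O(\log\lambda)$ such steps. Finally, $\beta_{j_2}\le e^{-\lambda^{10}}$ and $n\le B_{j_2}\le\Lambda^2n$. ∎

### 5.2. The deferred equations

The subscripts $K$ and $D$ denote the kept and the deferred rows. Put $\eta=e^{-\lambda^9}/\sqrt n$ and $M(w)=\Gamma+2\mathcal Q(w,\cdot)$.

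**Proposition 5.4.** *With probability $1-o(1)$, some successful run has an endpoint $w$ with*

$$|a_D+\Gamma_Dw|_\infty\le\eta,\qquad\|M(w)^{-1}\|\le e^{\lambda^8}\sqrt n.$$

*Proof.* Condition on $a_K$, $\Gamma_K$, and $\mathcal Q$. With probability $1-o(1)$, the following all hold:

- A run is successful with conditional probability at least $1/2$.
- The vector $v$ in the first step is $o(\Delta_1)$.
- $\|\mathcal Q\|\le C\sqrt{n\Lambda}$, by (G2).

Let $\nu$ be the law of the endpoint, restricted to successful runs. It does not depend on $(a_D,\Gamma_D)$.

**Step 1: a ball in which $\nu$ is spread out.** Every endpoint satisfies $\langle w,d_1\rangle=\Delta_1^2$. If $|w-w^\circ|\le\Delta_1/4$, then $|w^\circ|\le C\Delta_1$ and $\langle w^\circ,z\rangle\ge\Delta_1^2/2$, where $z$ is the random vector of the first step. Hence every ball of radius $\Delta_1/4$ has $\nu$-measure at most $e^{-c\Lambda^{23}}$.

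Put $\theta=k^{-2}$ and $r_i=(1-\theta^2/2)^iC_1\Delta_1$. Let $\mu_i$ be the supremum of the measures of balls of radius $r_i$. Then $\mu_0\ge1/2$, and $r_i$ falls below $\Delta_1/4$ after $O(\lambda^{28})$ steps. So there is a first index $i=O(\lambda^{28})$ with $\mu_{i+1}<e^{-\lambda^{17}}\mu_i$. It satisfies $\mu_i\ge e^{-C\lambda^{45}}$ and $r:=r_i\ge\Delta_1/4$.

Choose a ball of radius $r$, with center $w^\circ$, whose measure is at least $\mu_i/2$. For any unit vector $u$, its cap $\langle w-w^\circ,u\rangle\ge\theta r$ lies in a ball of radius $r_{i+1}$. Each such cap therefore has measure at most $e^{-\lambda^{17}}\mu_i$.

Let $P$ project onto $(w^\circ)^\perp$, and let $A$ be the part of the ball where $|Pw|\ge r/2$. The rest of the ball is covered by two such caps and one ball of radius $r_{i+1}$. Hence $\nu(A)\ge\mu_i/4$.

**Step 2: many runs meet the deferred equations.** Put $X(w)=a_D+\Gamma_Dw$. Let $Z$ count the successful runs with $w\in A$ and $|X(w)|_\infty\le\eta$.

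Condition also on $a_D$ and $\Gamma_Dw^\circ$. With probability $1-o(1)$, we have $|\Gamma_Dw^\circ|\le\sqrt{2k}\,|w^\circ|$. For $w\in A$, the vector $X(w)$ is then Gaussian with covariance $|Pw|^2I$ and with mean of norm at most $C\sqrt k\,r$. It lies in the cube with probability at least
$$p_0:=(c\eta/\Delta_1)^k\ge e^{-2\lambda^{16}}.$$
Thus $\mathbb EZ\ge T\nu(A)p_0\to\infty$.

Fix $w'\in A$. We have $|\langle Pw,Pw'\rangle|\le\theta r^2$ for all $w\in A$ outside two caps, whose total measure is at most $8e^{-\lambda^{17}}\nu(A)$. For such pairs, the coordinates of $X(w)$ and $X(w')$ have correlation at most $4\theta$. On the cube, their joint density is then at most $e^{C\theta k}=1+o(1)$ times the product of their densities. Therefore
$$\mathbb EZ^2\le\mathbb EZ+\big(1+o(1)+8e^{-\lambda^{17}}/p_0\big)(\mathbb EZ)^2=(1+o(1))(\mathbb EZ)^2.$$
So $Z\ge T\nu(A)p_0/2$ with probability $1-o(1)$.

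**Step 3: few of these runs are ill conditioned.** Undo the conditioning of Step 2, and fix the endpoint $w$ of a successful run. Then $\|M_K^+\|_F^2\le2\Lambda^2n$. Let the columns of $W$ be an orthonormal basis of $\ker M_K$, and let $P_w$ project onto $w^\perp$. We have
$$\Gamma_D=(X-a_D)w^\top/|w|^2+\Gamma_DP_w.$$
Given $(a_D,\Gamma_DP_w)$, the density of $X$ is at most $\Delta_1^{-k}$. We may therefore fix $X$ in the cube, at the cost of a factor $(2\eta/\Delta_1)^k$, and let $a_D$ and $\Gamma_DP_w$ keep their original independent laws.

The rows of $M_D$ are then independent. The inner product of a row with a fixed unit vector $u$ has density at most $\Lambda^C$. Indeed, if $|P_wu|\ge1/2$, the Gaussian part gives this bound. Otherwise the entry of $a_D$ gives it, since that entry has density at most $C\sqrt\Lambda/\omega$. Also $\mathbb E\|M_DM_K^+\|_F^2\le\Lambda^Cn$.

By (G3) and Markov's inequality, except with probability $\Lambda^Ce^{-\lambda^8/3}$,
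$$\|(M_DW)^{-1}\|\le\sqrt k\,e^{\lambda^8/3},\qquad\|M_DM_K^+\|\le e^{\lambda^8/3}\sqrt n.$$
Since
$$M^{-1}y=M_K^+y_K+W(M_DW)^{-1}(y_D-M_DM_K^+y_K),$$
these bounds give $\|M^{-1}\|\le e^{\lambda^8}\sqrt n$.

The expected number of runs that are counted by $Z$ and violate this bound is at most
$$T\nu(A)(2\eta/\Delta_1)^k\Lambda^Ce^{-\lambda^8/3}=o(T\nu(A)p_0),$$
because $k=O(\lambda^7)$. Together with Step 2, this proves the claim. ∎

### 5.3. Newton's method

**Proposition 5.5.** *With probability $1-o(1)$, the following holds for every endpoint $w$ as in Proposition 5.4. Newton's method for $f$, started at $w$, converges quadratically to a zero $w^*$ with $|w^*|\le C\Delta_1$, and $\|Df^{-1}\|\le n$ along the iterates.*

*Proof.* Put $D_0=\lceil\Lambda^{28}\rceil$ and $D_b=2^bD_0$. Order the singular vectors of $\Gamma$ by increasing singular value. Block 0 consists of the first $D_0$ vectors, and block $b\ge1$ consists of those with indices in $(D_{b-1},D_b]$.

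Write $v_b$ and $y_b$ for the components in the right and left blocks, and define
$$\|v\|_+=\sum_b\sqrt{D_b}\,|v_b|,\qquad\|y\|_-=\max_b|y_b|/\sqrt{D_b}.$$
With probability $1-o(1)$, we have

$$\|v\|_+\le\sqrt{D_0}\,|v_0|+C\Lambda\sqrt n\,\|\Gamma v\|_-, \tag{5.3}$$

$$\|\mathcal Q(v,v')\|_-\le C\sqrt{\Lambda/D_0}\,\big(\|v\|_+|v'|+|v|\,\|v'\|_+\big). \tag{5.4}$$

Inequality (5.3) follows from (G1). For (5.4), write
$$\mathcal Q(v,v')=\sum_b\big[\mathcal Q(v_b,v'_{\le b})+\mathcal Q(v_{<b},v'_b)\big].$$
By (G2), the component in left block $b'$ of $\mathcal Q$, restricted to the right blocks $0,\dots,b$, has norm at most $C\sqrt\Lambda(\sqrt{D_{b'}}+\sqrt{D_b})$.

The left singular vectors of $\Gamma$ are uniformly distributed. Hence $\|a\|_-\le2|a|/\sqrt n$, and the $k$ deferred coordinate vectors have $\|\cdot\|_-\le2/\sqrt n$.

The vector $g_{j_2}$ is independent of $\Gamma$. The terms $\mathcal R$ and $\mathcal Q_D$ are independent of $\Gamma$ and of the runs. By (G2) and a union bound over the $T$ runs, every endpoint satisfies
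$$\|(\varsigma_i^{-1}g_{j_2,i})_i\|_-\le C\sqrt\Lambda,\qquad|\mathcal Q_D(w,w)|\le n^{-0.9},$$
$$\|\mathcal R(w)\|_-\le n^{-1.4},\qquad\|D\mathcal R(w)v\|_-\le n^{-0.9}\|v\|_+ .$$
For $w$ as in Proposition 5.4, both $f(w)$ and $f(w)-\mathcal R(w)$ therefore have $\|\cdot\|_-\le e^{-\lambda^9/2}/n$.

Apply (5.3) and (5.4) to the identity $\Gamma w=(f(w)-\mathcal R(w))-a-\mathcal Q(w,w)$. Since $|w|\le C\Lambda^{11.5}/\sqrt n$, the quadratic term can be absorbed, and we get $\|w\|_+\le C\sqrt{D_0}\,\Lambda^{11.5}/\sqrt n$. Then (5.4) gives

$$\|2\mathcal Q(w,v)\|_-\le C\Lambda^{-2}n^{-1/2}\|v\|_+. \tag{5.5}$$

We now invert $M=M(w)$ between the two norms. Let $\|y\|_-\le1$. By (5.3), (5.5), and a Neumann series, there is a vector $v'$ with $v'_0=0$ and $\|v'\|_+\le C\Lambda\sqrt n$ such that $y-Mv'$ lies in block 0. This remainder has Euclidean norm at most $2\sqrt{D_0}$. So $v''=M^{-1}(y-Mv')$ satisfies $|v''|\le2\sqrt{D_0}\,e^{\lambda^8}\sqrt n$.

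A second use of (5.3) and (5.5) gives $\|v'+v''\|_+\le\frac12e^{2\lambda^8}\sqrt n$. The term $D\mathcal R(w)$ is a negligible perturbation, so
$$\|Df(w)^{-1}\|_{-\to+}\le e^{2\lambda^8}\sqrt n.$$

By (G2), the degree-$l$ part of $\mathcal R$ is given by a tensor of injective norm at most $Cl\Lambda^{l/2}\sqrt n$. Hence $\|D^2\mathcal R\|\le\Lambda^C$ on the ball of radius $\Lambda^{12}/\sqrt n$. Together with (5.4), this shows that $Df$ is $\Lambda^C$-Lipschitz there, from $\|\cdot\|_+$ to $\|\cdot\|_-$.

Since $(e^{2\lambda^8}\sqrt n)^2\Lambda^Ce^{-\lambda^9/2}/n\to0$, the theorem (K) applies in these norms and gives the claim. ∎

**Proof of Theorem 1.1.** Take the first run that satisfies Proposition 5.4. Let $w^*$ be the zero given by Proposition 5.5, and put $x^*=R_x(w^*)$. Under $\mathsf P$, this point is independent of the inequality polynomials given $x$. Hence, for $i>n$,
$$\mathbb E\big(F_i(x^*)-F_i(x)\big)^2\le C\Lambda\Delta_1^2\le C\Lambda^{24}/n.$$
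By Chebyshev's inequality and (1.2), all these differences are below $\ell_i/4$, except with probability $C/\Lambda$.

Each $F_i(x)$ lies in the middle half of $I_i$. So $x^*$ solves (1.1) with margins $\ell_i/4$. After $n$ Newton iterations the error is doubly exponentially small in $n$, while $L\le e^{C\Lambda^2}$ with probability $1-o(1)$. The test of Section 2.2 is therefore passed.

Theorem 4.4 transfers this conclusion from $\mathsf P$ to the actual input. ∎

## 6. Concluding remarks

We have shown that a log barrier method finds real zeros of square Kostlan systems subject to a nearly linear number of inequalities, in polynomial time and with high probability. Three questions remain open.

1. **A linear number of inequalities.** The logarithms in Lemmas 4.1 and 4.2 prevent us from reaching $m=cn$. We also do not know whether an algorithmic threshold lies strictly below the threshold for existence.
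2. **Average running time.** This would require an algorithm for the exceptional inputs, including a way to certify infeasibility.
3. **Other degrees.** The proof uses $p_i\ge2$, so it does not cover linear inequalities. Degrees above $\log n$ are not treated.

## Appendix A. Proofs of Lemmas 4.1 and 5.2

We use standard facts on interlacing [9] and on Gaussian matrices [4].

*Proof of Lemma 4.1.* Write $J=\sum_{l>q}\sigma_lu_lo_l^\top$ with increasing $\sigma_l$, and put $\sigma_l=0$ for $l\le q$. The orthonormal basis $o_1,\dots,o_n$ can be taken uniformly distributed and independent of $(\sigma_l,u_l)_l$.

The matrix $J$ is a submatrix of a square Gaussian matrix. By (G1), the event that $\sigma_l\le Cl/\sqrt n$ for all $l\ge q$ fails with probability at most $Ce^{-cq}$. By Cauchy–Schwarz, its complement contributes the last term of the lemma. In the rest of the proof, $\|\cdot\|$ is the $L^2$ norm on this event.

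For $i<l$, rotate the pair $(o_i,o_l)$ continuously through a right angle. This preserves the law and the event. Therefore
$$\|\langle Y,o_i\rangle\|\le\|\langle Y,o_l\rangle\|+\frac{Cl}{\sqrt n}\big(\|\nabla_{il}Y\|+\|\nabla_{li}Y\|\big).$$
Here $\nabla_{il}$ is the derivative in the direction $u_io_l^\top$, taken to be zero if $i\le q$. These directions are orthonormal.

Put $\mathcal L_0=[1,q]$, and put $\mathcal L_s=(2^{s-1}q,\,2^sq]$ for as long as $2^sq\le n$. Let $m_s$ be the root mean square of $\|\langle Y,o_l\rangle\|$ over $l\in\mathcal L_s$. Taking the root mean square of the last display over $i\in\mathcal L_s$ and $l\in\mathcal L_{s+1}$ gives
$$m_s\le m_{s+1}+Cn^{-1/2}\|\nabla_JY\|.$$
There are $O(\Lambda)$ blocks, and the last one satisfies $m_s\le2\|Y\|/\sqrt n$. Since $\|\Pi Y\|^2=qm_0^2$, the lemma follows. ∎

*Proof of Lemma 5.2.* We use induction on the number of rows. By rotation invariance, assume that $J'$ is diagonal with entries $\sigma_i$. Put $J=J'+\delta G$.

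Let $P_i$ project onto the kernel of the rows of $J$ other than row $i$. This kernel has dimension $k'+1$. Conditioning on those rows and using (G3), we get
$$\mathbb E\big((JJ^\top)^{-1}\big)_{ii}\le\min\Big\{\frac1{(k'-1)\delta^2},\ \frac{\mathbb E|P_ie_i|^{-2}}{\sigma_i^2}\Big\}.$$

Let $J^{(i)}$ be $J$ with row $i$ and column $i$ deleted. Let $\delta g$ be column $i$ of $J$ without its $i$-th entry, so that $g$ is standard Gaussian and independent of $J^{(i)}$. Then $|P_ie_i|^{-2}=1+\delta^2|(J^{(i)})^+g|^2$.

Let $b$ denote the bound claimed in the lemma. The matrix $J^{(i)}$ satisfies the same hypotheses, so induction gives $\mathbb E|P_ie_i|^{-2}\le1+\delta^2b$. Use the first bound in the minimum for the $e$ omitted indices and the second bound for the others. This yields
$$\mathbb E\|J^+\|_F^2\le\frac{e}{(k'-1)\delta^2}+B(1+\delta^2b)\le\frac b2+\frac b2=b.\qquad∎$$
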